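\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\bd}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Map Color Theorems for Simplicial Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{simplicial complex, chromatic quasipolynomial, nowhere-zero flow, cellular matroid, van Kampen obstruction}

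\begin{abstract}
We determine the dimensions in which the map color and flow theorems of graph theory survive for the colorings and flows of cell complexes introduced by Beck, Breuer, Godkin and Martin. Every $d$-dimensional subcomplex of a triangulated $n$-manifold is $4$-colorable if $3n<4d$. If $n<2d$, its chromatic number is bounded in terms of the codimension. If $n=2d$, there is a bound of Heawood type, and an analogue of Jaeger's $8$-flow theorem holds regardless of the topology of the manifold. If $n>2d$ and $d$ is odd, there is no bound, even on spheres. The proofs rest on lower bounds for the rank function of the cellular matroid.
\end{abstract}

\maketitle

\section{Introduction}

How many values are needed for a proper coloring, or a nowhere-zero flow, of a complex of arbitrary dimension? We first recall the answers for graphs.

The chromatic number of a graph can be arbitrarily large, but geometry restricts it. Four colors suffice on the sphere, and Heawood's bound takes over on other surfaces. Flows behave better still. Jaeger \cite{Jae} proved that every bridgeless graph has a nowhere-zero flow in $\Z_2^3$; Seymour \cite{Sey} replaced this group by $\Z_6$; and Tutte conjectured that $\Z_5$ suffices. A flow on the dual of a triangulated surface is a $1$-cocycle of the triangulation, that is, a coloring up to monodromy \cite{DGMVZ}. So every triangulated surface has a nowhere-zero cocycle with boundedly many values, even though no fixed number of colors works for all surfaces.

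Beck, Breuer, Godkin and Martin \cite{BBGM}, building on work of Beck and Kemper \cite{BK}, carried these notions over to a $d$-dimensional cell complex $X$ with top boundary matrix $\bd$. A coloring $c$ assigns elements of an Abelian group to the $(d-1)$-cells, and it is proper if $c\,\bd$ has no zero entry. A flow is an element of $\ker\bd$. They showed that the functions
\begin{align*}
\chi^*_X(k) &= \text{number of proper $\Z_k$-colorings of $X$},\\
\varphi^*_X(k) &= \text{number of nowhere-zero $\Z_k$-flows of $X$}
\end{align*}
are quasipolynomials, and interpreted their values at negative integers; see also \cite{DM}. The classical theorems above concern a different question, namely when these functions are \emph{positive}. Burdick \cite{Bur} raised this question for flows on simplicial complexes and gave partial bounds. Vertex colorings of triangulated manifolds have also been studied \cite{LM}, but for $d>1$ they are a different notion.

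We find exactly the dimensions in which geometry forces a bound. Let $X$ be the $d$-skeleton of a triangulated closed $n$-manifold $M$, with $d<n$. For even $d$ a nonzero constant coloring is proper, so let $d$ be odd. Then the chromatic number of $X$ behaves as follows.
\[
\begin{array}{lll}
3n<4d: & \text{it is $3$ or $4$} & \text{(Theorem~\ref{four})},\\[2pt]
n<2d: & \text{it is at most $(n-d+1)(n-d+2)$} & \text{(Theorem~\ref{six})},\\[2pt]
n=2d: & \text{it is bounded in terms of $\dim H_d(M;\FF)$} & \text{(Theorem~\ref{heawood})},\\[2pt]
n>2d: & \text{it is unbounded, even for spheres} & \text{(Proposition~\ref{unbounded})}.
\end{array}
\]
More generally, $2^{\lceil 4/\varepsilon\rceil}$ colors suffice whenever $n\le(2-\varepsilon)d$, however large $d$ is. For $n=2d$ the dependence on $M$ cannot be removed. Nevertheless, $M$ always has a nowhere-zero $d$-cocycle in $\Z_2^a$ with $a=\binom{2d+1}{d}$ (Theorem~\ref{jaeger}); for $d=1$ this is Jaeger's group $\Z_2^3$. Dually, the $j$-skeleta of the cell complexes dual to triangulated $n$-manifolds admit nowhere-zero flows in one fixed finite group if and only if $n\ge 2j$ or $n-j$ is even (Corollary~\ref{dichotomy}).

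As in Jaeger's proof, the main step is to partition the top-dimensional faces into few independent sets of a binary matroid. For graphs the required rank bounds come from counting edges. In Section~\ref{rank-section} we prove the higher-dimensional substitute: if $X$ embeds in $S^{2m}$, then any set $J$ of columns of $\bd$ has rank at least $\frac{d+1-m}{m+2}|J|$ modulo~$2$. In Section~\ref{coloring-section} we deduce the coloring theorems, and in Section~\ref{middle-section} we treat the critical dimension $n=2d$.

The rank bounds belong to the circle of ideas around the Gr\"unbaum--Kalai--Sarkaria inequality for the face numbers of a $d$-complex in $\R^{2d}$, proved by Adiprasito \cite{Adi} for piecewise linear embeddings. The plan of combining algebraic shifting with van Kampen's obstruction is due to Kalai and Sarkaria \cite{Kal,Sar}. The use of an anisotropic quadratic form in characteristic~$2$ is due to Papadakis and Petrotou \cite{PP}, and anisotropy on the moment curve appears in \cite{AHKKS}. Section~\ref{middle-section} relies on the Lefschetz theorem of Adiprasito, Papadakis and Petrotou \cite{APP}.

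The threshold $n=2d$ is sharp, but we do not show that any of our numbers of colors is optimal, and our results give nothing new about Tutte's conjectures for graphs.

\section{Background}

Throughout, $X$ is a finite simplicial complex of dimension $d\ge1$ whose vertices lie in $[N]=\{1,\dots,N\}$. As in \cite{BBGM}, its $d$-faces are called \emph{facets} and its $(d-1)$-faces \emph{ridges}. They form sets $F$ and $R$, and $\bd$ is the $R\times F$ boundary matrix, each face being oriented by increasing order. For $J\subseteq F$, let $\rho(J)$ be the rank \emph{over $\FF$} of the columns of $\bd$ indexed by $J$. Embeddings are topological unless otherwise stated.

\subsection{Colorings}

\begin{definition}
Let $A$ be an Abelian group. An \emph{$A$-coloring} of $X$ is a row vector $c\in A^R$. It is \emph{proper} if $c\,\bd$ is nowhere zero. We call $X$ \emph{$k$-colorable} if $\chi^*_X(k)>0$, and the least such $k$ is its \emph{chromatic number}.
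\end{definition}

\begin{example}\label{parity}
If $d$ is even, the constant coloring $1$ gives the value $1-1+\cdots+1=1$ on each facet, so $X$ is $2$-colorable. If $d$ is odd, the boundary of a $(d+1)$-simplex is not $2$-colorable, since the $d+2$ entries of $c\,\bd$ sum to zero modulo~$2$.

Let $\Delta_{N,d}$ be the $d$-skeleton of the simplex on $[N]$, with $d$ odd. Fix a finite group $A$. If $N$ is large, Ramsey's theorem provides, for each $A$-coloring $c$, a facet whose $d+1$ ridges have the same color. On this facet $c\,\bd$ vanishes. So $\Delta_{N,d}$ has no proper $A$-coloring.
\end{example}

We will produce colorings in two ways. The first follows Jaeger. It uses Edmonds' theorem \cite{Edm} that a matroid with rank function $r$ can be partitioned into $a$ independent sets if $|J|\le a\,r(J)$ for all $J$.

\begin{lemma}\label{digits}
If $a$ is a positive integer and $|J|\le a\,\rho(J)$ for all $J\subseteq F$, then $\chi^*_X(2^a)\ge 2^{a|R|-|F|}$.
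\end{lemma}

\begin{proof}
Partition $F$ into sets $B_0,\dots,B_{a-1}$ that are independent over $\FF$. Write $c=\sum_{i<a}2^ic_i$ with $c_i\in\{0,1\}^R$, and choose $c_0,c_1,\dots$ in turn. Once $c_0,\dots,c_{i-1}$ are fixed, the residue of $(c\,\bd)_\sigma$ modulo $2^{i+1}$ depends only on the parity of $(c_i\bd)_\sigma$, and it is nonzero for at least one parity. Prescribe such a parity for each $\sigma\in B_i$. By independence, $2^{|R|-|B_i|}$ vectors $c_i$ comply. Every resulting $\Z_{2^a}$-coloring is proper.
\end{proof}

\begin{lemma}\label{greedy}
Suppose that for every nonempty $J\subseteq F$, some ridge lies in at least one and at most $s$ members of $J$. Then $\chi^*_X(k)\ge(k-s)^{|R|}$ for all $k>s$.
\end{lemma}

\begin{proof}
Put $J_0=F$. While $J_i$ is nonempty, choose such a ridge $r_i$ for $J_i$, and delete the facets containing it to obtain $J_{i+1}$. Color the unchosen ridges arbitrarily, and then color the $r_i$ in decreasing order of $i$. For each facet in $J_i\sm J_{i+1}$, the last ridge to be colored is $r_i$, and that facet excludes exactly one value for it.
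\end{proof}

\subsection{Manifolds and Duality}

A \emph{triangulated $n$-manifold} $M$ is a finite connected simplicial complex in which the link of every face with $t\ge1$ vertices is a piecewise linear sphere of dimension $n-t$. Its dual cell complex $M^*$ has a $j$-cell for each $d$-face of $M$, where $j=n-d$. For instance, the boundary of a simple polytope is such a dual complex. If $M$ is oriented, or if $2A=0$, the boundary maps of $M^*$ over $A$ are the coboundary maps of $M$. In that case the $A$-flows on the $j$-skeleton of $M^*$ are the $A$-valued $d$-cocycles of $M$. In particular, a proper coloring $c$ of the $d$-skeleton of $M$ gives the nowhere-zero flow $c\,\bd$.

\subsection{The van Kampen Obstruction}

Let $m\ge1$. Two $(m+1)$-subsets of $[N]$ \emph{interlace} if they are disjoint and their elements alternate in increasing order. Place each $v\in[N]$ at $\gamma(v)$, where $\gamma(t)=(t,t^2,\dots,t^{2m})$. Then the simplices spanned by two disjoint $(m+1)$-sets meet if and only if the sets interlace, and in that case they cross in one point.

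\begin{lemma}\label{vk}
Let $W$ be a function on ordered pairs of $(m+1)$-subsets of $[N]$, with values in a field of characteristic $2$. Suppose that $W$ vanishes on pairs that are not disjoint, and that $W$ is an $m$-cycle in each variable when the other is fixed.
\begin{enumerate}[{\rm (1)}]
\item The sum of $W$ over all ordered interlacing pairs is zero.
\item Suppose also that $W$ is symmetric and is supported on pairs of faces of a complex that embeds in $S^{2m}$. Then the sum of $W$ over all unordered interlacing pairs is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We can write $W=\sum_i z_i\otimes z_i'$ with $m$-cycles $z_i,z_i'$. Realize the $z_i$ on the points $\gamma(v)$ and the $z_i'$ on the points $\gamma(v+\frac12)$. Our sum is then the sum of the intersection numbers of $z_i$ with $z_i'$, and these vanish in $\R^{2m}$.

(2) The $m$-skeleton of the complex embeds in $\R^{2m}$. Consider functions on the unordered pairs of its disjoint $m$-faces. Van Kampen's theorem \cite{vK} (see also \cite{MTW}) says that, modulo~$2$, the indicator function of the crossing pairs is a sum of indicator functions of sets
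\[
\{\{\sigma,\tau\}:\sigma\supset\pi\},
\]
where $\tau$ is a fixed $m$-face and $\pi$ is a fixed $(m-1)$-face disjoint from it. The sum of $W$ over each such set is zero by the cycle condition.
\end{proof}

\section{The Rank of an Embedded Complex}\label{rank-section}

Fix $m\ge1$. Enlarging $N$ if necessary, assume that $N\ge2m+3$. In this section $K=\FF(x_1,\dots,x_N)$. Identify the $i$-chains of the simplex on $[N]$ with $\bigwedge^{i+1}K^N$, so that a face $\sigma$ is the product $e_\sigma$ of the basis vectors $e_v$, $v\in\sigma$.

For $0\le r<N$, let $\bd_r$ be contraction with the linear form $e_v\mapsto x_v^r$:
\[
\bd_r e_\sigma=\sum_{v\in\sigma}x_v^r\,e_{\sigma\sm v}\,.
\]
These operators preserve the chains of any subcomplex. Moreover, $\bd_r$ is conjugate to the ordinary boundary map $\bd_0$ by the diagonal map $e_\sigma\mapsto(\prod_{v\in\sigma}x_v^r)e_\sigma$. Therefore
\begin{equation}\label{same-rank}
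\dim\bd_r(K^J)=\rho(J)\qquad\text{for all }J\subseteq F.
\end{equation}
By the Vandermonde determinant, our $N$ linear forms are independent. Let $f_0,\dots,f_{N-1}$ be the dual basis of $K^N$, and put $f_I=\bigwedge_{r\in I}f_r$. Then $\bd_rf_I=f_{I\sm r}$ if $r\in I$, and $\bd_rf_I=0$ otherwise.

\subsection{An Anisotropic Form}

Put $L=\{0,\dots,m+1\}$ and
\[
\cZ=\Big\{y\in\textstyle\bigwedge^{m+1}K^N:\ \bd_ry=0\text{ for all }r\in L\Big\}.
\]
This space is spanned by the $f_I$ with $|I|=m+1$ and $I\cap L=\emptyset$, so its dimension is $\binom{N-m-2}{m+1}$. Define
\[
\Res(\sigma,\tau)=\prod_{u\in\sigma,\ v\in\tau}(x_u+x_v),\qquad
\Van(S)=\prod_{u<v\text{ in }S}(x_u+x_v),
\]
and for $y=\sum y_\sigma e_\sigma\in\cZ$ let
\[
Q(y)=\sum_{\{\sigma,\tau\}\text{ interlacing}}y_\sigma\,y_\tau\Res(\sigma,\tau).
\]

\begin{proposition}\label{no-stress}
No nonzero element of $\cZ$ is supported on a complex that embeds in $S^{2m}$.
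\end{proposition}

\begin{proof}
For $y,y'\in\cZ$, put $W(\sigma,\tau)=y_\sigma y'_\tau\Res(\sigma,\tau)$. This vanishes if $\sigma$ meets $\tau$. For each $m$-element set $\pi$,
\[
\sum_{v\notin\pi}W(\pi\cup v,\tau)=y'_\tau\Res(\pi,\tau)\sum_{v\notin\pi}y_{\pi\cup v}\prod_{u\in\tau}(x_v+x_u)=0,
\]
because the last product is a fixed polynomial of degree $m+1$ evaluated at $x_v$. The same holds in the second variable, so Lemma~\ref{vk} applies. Part (1) gives $Q(y+y')=Q(y)+Q(y')$. Part (2) gives $Q(y)=0$ if $y$ is supported on a complex that embeds in $S^{2m}$. It remains to show that $Q(y)\ne0$ for all nonzero $y\in\cZ$.

Let $S\subseteq[N]$ have $2m+3$ elements, and put $\lambda_v=\prod_{u\in S\sm v}(x_u+x_v)^{-1}$ for $v\in S$. By Lagrange interpolation, $\sum_{v\in S}\lambda_vg(x_v)=0$ for every polynomial $g$ of degree at most $2m+1$. Define an $m$-chain $y^S$, supported on subsets of $S$, by
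\[
y^S_\sigma=\Van(S)\Van(\sigma)\prod_{v\in\sigma}\lambda_v\,.
\]
For $\pi\subset S$, the coefficient of $e_\pi$ in $\bd_ry^S$ is a multiple of
\[
\sum_{v\in S}\lambda_vx_v^r\prod_{u\in\pi}(x_u+x_v).
\]
This is zero for $r\le m+1$, so $y^S\in\cZ$. If $\sigma\cup\tau=S\sm w$, then
\[
y^S_\sigma y^S_\tau\Res(\sigma,\tau)=\Van(S)^2\Van(S\sm w)\prod_{v\in S\sm w}\lambda_v=\Van(S)^3\prod_{v\in S}\lambda_v=\Van(S).
\]
There is one unordered interlacing pair for each $w\in S$, and $|S|$ is odd. Hence $Q(y^S)=\Van(S)$.

Now let $T$ range over the $(m+1)$-subsets of $\{2,\dots,N-1\}$ with no two consecutive elements. There are $\binom{N-m-2}{m+1}$ of them. Put
\[
S(T)=T\cup\{v-1:v\in T\}\cup\{N\}.
\]
Use the lexicographic monomial order with $x_N>\dots>x_1$. If $S(T)=\{s_0<\dots<s_{2m+2}\}$, the leading monomial of $\Van(S(T))$ is $\prod_ix_{s_i}^i$. In it, $x_v$ has odd exponent exactly when $v\in T$. By additivity,
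\[
Q\Big(\sum_Ta_T\,y^{S(T)}\Big)=\sum_Ta_T^2\Van(S(T))\qquad(a_T\in K).
\]
After we clear the denominators of the $a_T$, the nonzero summands on the right have distinct leading monomials, because their exponents differ modulo~$2$. So the sum is nonzero unless every $a_T$ is zero. It follows that the $y^{S(T)}$ are linearly independent, hence a basis of $\cZ$, and that $Q$ vanishes only at $0$.
\end{proof}

\subsection{Rank Inequalities}

\begin{theorem}\label{rank}
Suppose that $X$ embeds in $S^{2m}$, where $1\le m\le d$. Then
\[
(d+1-m)\,|J|\le(m+2)\,\rho(J)\qquad\text{for all }J\subseteq F.
\]
\end{theorem}

\begin{proof}
Expand a nonzero $y\in K^J$ in the basis $(f_I)$. We claim that some term has $|I\sm L|\le m$, that is, $|I\cap L|\ge d+1-m$.

Suppose not. Choose a term $f_I$ with $|I\cap L|$ maximal, and an $(m+1)$-set $I'\subseteq I\sm L$. Apply to $y$ all the operators $\bd_r$ with $r\in I\sm I'$. The result is an $m$-chain of $X$, and it is nonzero because it involves $f_{I'}$. A term $f_{I''}$ of $y$ survives only if $I''\supseteq I\sm I'$. In that case $I''\cap L=I\cap L$ by maximality, and all of these indices are removed. So the resulting chain lies in $\cZ$, contrary to Proposition~\ref{no-stress}.

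Order the sets $I$ totally, so that a larger value of $|I\cap L|$ makes $I$ larger. By Gaussian elimination, $K^J$ has a basis whose $|J|$ members have distinct leading terms $f_I$. By the claim, each of these sets $I$ contains at least $d+1-m$ elements of $L$. Fix $r\in L$. Since $\bd_ry$ records the coefficients in $y$ of all $f_I$ with $r\in I$, the basis vectors whose leading set contains $r$ have independent images under $\bd_r$. By \eqref{same-rank}, there are at most $\rho(J)$ of them. Summing over $r\in L$ proves the theorem.
\end{proof}

Below the critical dimension, the theorem passes to all manifolds through their links. For $J\subseteq F$ and a face $\tau$, write $\lk_J\tau=\{\sigma\sm\tau:\tau\subseteq\sigma\in J\}$.

\begin{corollary}\label{rank-manifold}
Suppose that $X$ is a subcomplex of a triangulated $n$-manifold, where $d<n<2d$. Then
\[
\big(d-\lfloor n/2\rfloor\big)\,|J|\le\big(\lceil n/2\rceil+1\big)\,\rho(J)\qquad\text{for all }J\subseteq F.
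\]
\end{corollary}

\begin{proof}
Write $n=2m+t$ with $t\in\{1,2\}$. Then $1\le m\le d-t$, and
\[
m+2=\lceil n/2\rceil+1,\qquad(d-t)+1-m=d-\lfloor n/2\rfloor.
\]
Given a nonempty $J$, choose a $t$-element subset $\tau$ of one of its members, and let $J'$ consist of the members not containing $\tau$. The rows of $\bd$ indexed by ridges containing $\tau$ vanish on $J'$. On $J\sm J'$ they form the boundary matrix of $\lk_J\tau$, modulo~$2$. Hence
\[
\rho(J)\ge\rho(\lk_J\tau)+\rho(J').
\]
Now $\lk_J\tau$ is a set of $(d-t)$-faces of a $2m$-sphere. Apply Theorem~\ref{rank} to it, and induction to $J'$.
\end{proof}

\section{Colorings}\label{coloring-section}

\subsection{Upper Bounds}

Our first bound does not grow with the dimension, as long as $n/d$ stays away from $2$.

\begin{theorem}\label{four}
Let $a$ be an integer. In each of the following cases, $\chi^*_X(2^a)\ge2^{a|R|-|F|}>0$.
\begin{enumerate}[{\rm (1)}]
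\item $X$ embeds in $S^{2m}$, where $1\le m\le d$, and $a\ge\frac{m+2}{d+1-m}$.
\item $X$ is a subcomplex of a triangulated $n$-manifold, where $d<n<2d$, and $a\ge\frac{\lceil n/2\rceil+1}{d-\lfloor n/2\rfloor}$.
\end{enumerate}
In particular, $X$ is $4$-colorable in case {\rm(1)} if $3m\le2d$, and in case {\rm(2)} if $3n<4d$. In case {\rm(2)} it is $2^{\lceil4/\varepsilon\rceil}$-colorable if $n\le(2-\varepsilon)d$ with $\varepsilon>0$.
\end{theorem}

\begin{proof}
Combine Lemma~\ref{digits} with Theorem~\ref{rank} or Corollary~\ref{rank-manifold}. In (1), the value $a=2$ is allowed exactly when $3m\le2d$. In (2), it is allowed exactly when $\lfloor3n/2\rfloor<2d$, that is, when $3n<4d$. If $n\le(2-\varepsilon)d$, the fraction in (2) is at most $(d+1)/(\varepsilon d/2)\le4/\varepsilon$.
\end{proof}

\begin{example}
Every $9$-dimensional complex in $\R^{12}$ is $4$-colorable, and so is every $99$-dimensional complex in $\R^{132}$.

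Dually, the $j$-skeleton of a simple $(n+1)$-polytope has a nowhere-zero $\Z_4$-flow whenever $n\ge4j\ge4$. Indeed, take $d=n-j$, and use (1) for even $n$ and (2) for odd $n$.
\end{example}

Our second bound holds for every large enough modulus. For planar graphs it is the six color theorem.

\begin{theorem}\label{six}
Let $1\le j\le d$. Suppose either that $j=d$ and $X$ embeds in $S^{2d}$, or that $j<d$ and $X$ is a subcomplex of a triangulated $(d+j)$-manifold. Then
\[
\chi^*_X(k)\ge\big(k+1-(j+1)(j+2)\big)^{|R|}>0\qquad\text{for all }k\ge(j+1)(j+2).
\]
\end{theorem}

\begin{proof}
Let $J\subseteq F$ be nonempty, let $\tau$ be a $(d-j)$-element subset of one of its members, and put $J'=\lk_J\tau$. Then $J'$ generates a $j$-complex that embeds in $S^{2j}$. Let $g$ be its number of ridges. Every boundary is a reduced cycle, and a single ridge is not, so $\rho(J')<g$. Theorem~\ref{rank} gives $|J'|<(j+2)g$. Hence one of these $g$ ridges, say $\pi$, lies in fewer than $(j+1)(j+2)$ members of $J'$. The ridge $\tau\cup\pi$ of $X$ lies in the same number of members of $J$, so Lemma~\ref{greedy} applies.
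\end{proof}

\subsection{Sharpness of the Threshold}

\begin{proposition}\label{unbounded}
Let $d$ be odd and let $A$ be a finite Abelian group.
\begin{enumerate}[{\rm (1)}]
\item For every $n>2d$, there is a simplicial $(n+1)$-polytope whose boundary has no nowhere-zero $A$-valued $d$-cocycle.
\item There is a triangulated $2d$-manifold whose $d$-skeleton has no proper $A$-coloring.
\end{enumerate}
\end{proposition}

\begin{proof}
By Example~\ref{parity}, choose $N$ so large that $\Delta_{N,d}$ has no proper $A$-coloring.

(1) The boundary of the cyclic $(n+1)$-polytope with $N$ vertices contains $\Delta_{N,d}$. Since $0<d<n$, every $d$-cocycle on this sphere has the form $c\,\bd$.

(2) A generic piecewise linear map from $\Delta_{N,d}$ to $S^{2d}$ has finitely many transverse double points. Each can be removed by taking a connected sum with $S^d\times S^d$ at that point. So $\Delta_{N,d}$ embeds piecewise linearly in a closed $2d$-manifold. By a theorem of Adiprasito and Pat\'akov\'a \cite{AP}, a complex that embeds piecewise linearly in a piecewise linear manifold is a subcomplex of some triangulation of that manifold.
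\end{proof}

Taking $A=\Z_{k!}$, which contains $\Z_1,\dots,\Z_k$, we see that the chromatic number is unbounded in both cases.

\section{Flows in the Middle Dimension}\label{middle-section}

In this section $M$ is a triangulated $2d$-manifold and $X$ is its $d$-skeleton. For $J\subseteq F$, let $\beta(J)$ be the dimension of the subspace of $H_d(M;\FF)$ spanned by the cycles supported on $J$.

\begin{theorem}\label{middle-rank}
For every $J\subseteq F$,
\[
|J|\le(d+2)\,\rho(J)+\binom{2d+1}{d}\beta(J).
\]
\end{theorem}

Adiprasito's inequality \cite{Adi} has the number of ridges in place of $\rho(J)$ and the Betti number of $M$ in place of $\beta(J)$. We need both refinements in order to obtain flows in a group that does not depend on $M$.

\subsection{Face Rings}

Put $D=2d+1$. Now let $K=\FF(p_{vi})$, with one indeterminate for each vertex $v$ and each $i\in\{0,\dots,D\}$. Let $K[M]$ be the face ring of $M$, in variables $u_v$, and put $u_\sigma=\prod_{v\in\sigma}u_v$. Set
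\[
\theta_i=\sum_vp_{vi}u_v,\qquad\Theta=(\theta_1,\dots,\theta_D),\qquad\cA=K[M]/\Theta.
\]
Let $\cN_i\subseteq\cA_i$ consist of the elements that annihilate $\cA_{D-i}$. If $|\sigma|=|I|$, write $[\sigma|I]=\det(p_{vi})_{v\in\sigma,\,i\in I}$. We use three known facts.

\begin{enumerate}[(F1)]
\item For each nonempty face $\tau$, the forms $\theta_1,\dots,\theta_D$ are a regular sequence on the face ring $K[\st\tau]$ of the closed star. For a vertex $v$, the ring $K[\st v]/\Theta$ is Gorenstein with socle in degree $D-1$ \cite[Chapter~II]{Sta}.

\item Let $Y$ be a subcomplex of $M$ of dimension $|I|-1$, where $I\subseteq\{0,\dots,D\}$. Consider the linear functionals $\phi$ on $K[Y]_{|I|}$ that vanish on the ideal $(\theta_i:i\in I)$. The map
\[
\phi\longmapsto\sum_{|\sigma|=|I|}\phi(u_\sigma)\,[\sigma|I]\,\sigma
\]
is an isomorphism from this space onto the top-dimensional cycles of $Y$ over $K$ \cite{TWW,APP}. In particular, $u_\sigma\ne0$ in $\cA_D$ for each $2d$-face $\sigma$ of $M$.

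\item Multiplication by $\theta_0$ is an isomorphism $\cA_d/\cN_d\to\cA_{d+1}/\cN_{d+1}$. This is the middle case of the generic hard Lefschetz theorem in characteristic~$2$ \cite{APP}; see also \cite{KX}. Orientability is not needed in this characteristic.
\end{enumerate}

Novik and Swartz \cite{NS} computed the dimension of $\cN_{d+1}$. We need explicit generators, which we extract from the partition complex of \cite{Adi,AY}.

\begin{lemma}\label{socle}
The space $\cN_{d+1}$ is contained in the span of the elements
\[
\sum_{\sigma\in F}c(\sigma)\,[\sigma|I]\,u_\sigma\,,
\]
where $c$ is a $K$-valued $d$-cocycle of $M$ and $I$ is a $(d+1)$-subset of $[D]$.
\end{lemma}

\begin{proof}
Let $P^i=\bigoplus_{|\tau|=i}K[\st\tau]$, the sum being over faces of $M$; thus $P^0=K[M]$. Define $\delta:P^i\to P^{i+1}$ by
\[
(\delta g)(\tau)=\sum_{v\in\tau}g(\tau\sm v)|_{\st\tau}\,.
\]
The part of this complex belonging to a monomial with support $\nu\ne\emptyset$ is the augmented cochain complex of the cone $\st\nu$. So $\delta$ is exact in every positive polynomial degree.

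Let $\Lambda^q=\bigwedge^qK^D$, let $\iota_v$ be contraction with $(p_{v1},\dots,p_{vD})$, and put $\iota_\nu=\prod_{v\in\nu}\iota_v$. The Koszul differential $\kappa=\sum_vu_v\iota_v$ on $P^i\otimes\Lambda^\bullet$ commutes with $\delta$. By (F1), it is exact at $P^i\otimes\Lambda^q$ when $i,q\ge1$.

Call $(g_0,\dots,g_{d+1})$ a \emph{staircase} if $g_i\in P^i\otimes\Lambda^i$ has polynomial degree $d+1-i$, and $\delta g_i=\kappa g_{i+1}$ for $0\le i\le d$.

\emph{Step 1: every $g_0$ that represents an element of $\cN_{d+1}$ starts a staircase.} Multiplication by $u_v$ defines a map $K[\st v]/\Theta\to\cA$. By (F2) it is nonzero, hence injective, on the one-dimensional socle. For every $f$ of degree $d-1$ we have $u_vg_0f=0$ in $\cA$, and so $g_0f=0$ in $K[\st v]/\Theta$. This ring is Gorenstein, so $g_0=0$ in it. Thus $\delta g_0=\kappa g_1$ for some $g_1$. For $i\ge1$ we have $\kappa\delta g_i=\delta\delta g_{i-1}=0$, so $\delta g_i$ lies in the image of $\kappa$, and we can continue. At the end, $\delta g_{d+1}$ has polynomial degree $0$ and lies in the image of $\kappa$, so it vanishes. Hence $c=g_{d+1}$ is a $d$-cocycle of $M$ with values in $\Lambda^{d+1}$.

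\emph{Step 2: an explicit staircase ending in $c$.} Regard $c$ as a function of lists of vertices, equal to zero on lists with a repetition. Put
\[
h_i(\tau)=\sum_{\nu\in\st\tau,\ |\nu|=d+1-i}u_\nu\,\iota_\nu\,c(\nu,\tau)\qquad(|\tau|=i).
\]
Since $\iota_v^2=0$, only squarefree monomials occur in $\kappa h_{i+1}$. For $|\tau|=i+1$, the coefficient of $u_\nu$ in $(\delta h_i+\kappa h_{i+1})(\tau)$ is
\[
\iota_\nu\Big(\sum_{v\in\tau}c(\nu,\tau\sm v)+\sum_{v\in\nu}c(\nu\sm v,\tau)\Big).
\]
If $\nu$ and $\tau$ are disjoint, this vanishes because $c$ is a cocycle. If they share one vertex, two equal terms cancel and the rest are zero. If they share more, all terms are zero. So $(h_i)$ is a staircase. It has $h_{d+1}=c$, and $h_0=\sum_\sigma u_\sigma\iota_\sigma c(\sigma)$ lies in the required span.

\emph{Step 3: $g_0\equiv h_0$ modulo $\Theta$.} The staircase $g_i'=g_i-h_i$ ends in $0$. We construct $b_d,\dots,b_0$, with $b_i\in P^i\otimes\Lambda^{i+1}$ of polynomial degree $d-i$, such that $\kappa g'_{i+1}=\kappa\delta b_i$. Take $b_d=0$. Given $b_i$, we have $\delta(g_i'+\kappa b_i)=0$ in positive polynomial degree. If $i\ge1$, it follows that $g_i'+\kappa b_i=\delta b_{i-1}$ for some $b_{i-1}$, and applying $\kappa$ gives the next relation. For $i=0$, it follows that $g_0'=\kappa b_0\in\Theta$.
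\end{proof}

\begin{proof}[Proof of Theorem~\ref{middle-rank}]
For $\omega\in K^J\subseteq K^F$ and a $(d+1)$-set $I\subseteq\{0,\dots,D\}$, put
\[
z_I(\omega)=\sum_{\sigma\in J}\omega_\sigma\,[\sigma|I]\,\sigma.
\]
Let $\Omega$ be the space of all $\omega$ such that $z_I(\omega)$ is a cycle for each of the $d+2$ sets $I$ containing $[d]$. Each set imposes $\rho(J)$ linear conditions, so
\begin{equation}\label{omega}
\dim\Omega\ge|J|-(d+2)\rho(J).
\end{equation}

Let $\omega\in\Omega$. For each of these $d+2$ sets $I$, (F2) gives a functional on $K[X]_{d+1}=K[M]_{d+1}$ that vanishes on $(\theta_i:i\in I)$ and sends $u_\sigma$ to $\omega_\sigma$. We claim that these functionals coincide. Indeed, a monomial of degree $d+1$ divisible by $u_v^2$ has a support $\tau$ of size at most $d$. Modulo $\theta_1,\dots,\theta_d$, one factor $u_v$ can be replaced by a combination of variables outside $\tau$, which enlarges the support. So the $u_\sigma$ span $K[M]_{d+1}$ modulo $\theta_1,\dots,\theta_d$, and the claim follows.

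The common functional $\phi$ vanishes on $(\theta_0,\dots,\theta_D)$. By (F2) again, $z_I(\omega)$ is a cycle for \emph{every} $I$. Send $\omega$ to the family of homology classes $[z_I(\omega)]\in H_d(M;K)$ with $I\subseteq[D]$. This is a linear map from $\Omega$ to a space of dimension $\binom{D}{d+1}\beta(J)$.

If $\omega$ is in its kernel, then $c(z_I(\omega))=0$ for every cocycle $c$ and every such $I$. By Lemma~\ref{socle}, $\phi$ vanishes on $\cN_{d+1}$. It also vanishes on $\theta_0\cA_d$, so $\phi=0$ by (F3), and $\omega=0$. Hence $\dim\Omega\le\binom{2d+1}{d}\beta(J)$. Compare with \eqref{omega}.
\end{proof}

\subsection{The Theorems of Jaeger and Heawood}

\begin{theorem}\label{jaeger}
Let $a=\binom{2d+1}{d}$. Every triangulated $2d$-manifold $M$ has a nowhere-zero $d$-cocycle with values in $\Z_2^a$. Equivalently, the $d$-skeleton of $M^*$ has a nowhere-zero $\Z_2^a$-flow.
\end{theorem}

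\begin{proof}
Consider the binary matroid represented by the $d$-faces in the quotient $C_d(M;\FF)/B_d(M;\FF)$ of chains by boundaries. The cycles supported on $J$ form a space of dimension $|J|-\rho(J)$, and the boundaries among them have codimension $\beta(J)$. So $J$ has rank $\rho(J)+\beta(J)$ in this matroid. Since $d+2\le a$, Theorem~\ref{middle-rank} and Edmonds' theorem partition $F$ into independent sets $B_1,\dots,B_a$. For each $i$, some linear functional on the quotient equals $1$ on all of $B_i$. These functionals are cocycles, and we take them as the $a$ coordinates.
\end{proof}

\begin{remark}
Suppose that $M$ is oriented and $H_d(M;\Z)$ has no $2$-torsion. Then every $d$-cocycle over $\FF$ lifts to an integer cocycle. Combining such lifts digit by digit, as in Lemma~\ref{digits}, gives $\varphi^*_Y(2^a)>0$ for the $d$-skeleton $Y$ of $M^*$.
\end{remark}

\begin{corollary}\label{dichotomy}
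Let $1\le j<n$. The following are equivalent.
\begin{enumerate}[{\rm (1)}]
\item There is a finite Abelian group $A$ such that, for every oriented triangulated $n$-manifold $M$, the $j$-skeleton of $M^*$ has a nowhere-zero $A$-flow.
\item There is a finite Abelian group $A$ such that the $j$-skeleton of every simple $(n+1)$-polytope has a nowhere-zero $A$-flow.
\item Either $n\ge2j$, or $n-j$ is even.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $d=n-j$. Clearly (1) implies (2), and (2) implies (3) by Proposition~\ref{unbounded}(1). To deduce (1) from (3), use Example~\ref{parity} if $d$ is even, Theorem~\ref{six} if $n>2j$, and Theorem~\ref{jaeger} if $n=2j$.
\end{proof}

\begin{theorem}\label{heawood}
Let $X$ be the $d$-skeleton of a triangulated $2d$-manifold $M$, and let $b=\dim H_d(M;\FF)$. Then $\chi^*_X(k)>0$ for every positive integer $k$ with
\[
\big(k-(d+1)(d+2)\big)\binom{k+d}{d}\ge(d+1)\binom{2d+1}{d}\,b.
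\]
\end{theorem}

\begin{proof}
If not, Lemma~\ref{greedy} gives a nonempty $J\subseteq F$ such that every ridge of a member of $J$ lies in at least $k$ members. Let $g_i$ be the number of $i$-element sets contained in members of $J$. For $i<d$, each such set lies in a ridge, so it can be extended by one vertex in at least $k+d-i$ ways. Thus $(i+1)g_{i+1}\ge(k+d-i)g_i$, and $g_d\ge\binom{k+d}{d}$. On the other hand $\rho(J)<g_d$, so Theorem~\ref{middle-rank} gives
\[
k\,g_d\le(d+1)|J|<(d+1)(d+2)\,g_d+(d+1)\binom{2d+1}{d}\,b.
\]
This contradicts the hypothesis on $k$.
\end{proof}

For $d=1$ the condition reads $(k-6)(k+1)\ge6b$, which agrees asymptotically with Heawood's bound.

\section{Further Directions}

Several questions remain open.

\begin{enumerate}
\item For odd $d$ and $3n<4d$, the $d$-skeleton of a triangulated $n$-manifold has chromatic number $3$ or $4$. Do three colors always suffice when $n/d$ is close enough to $1$? This would be an analogue of the weak $3$-flow theorem.

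\item Our bounds at $n=2d$ grow with $d$, but we know no lower bound that does. Is there an absolute constant $k$ such that every $d$-complex in $\R^{2d}$ is $k$-colorable? Could it be $4$?

\item For graphs, Tutte showed that the existence of a nowhere-zero flow depends only on the order of the group, and yields a bounded integer flow. Does Theorem~\ref{jaeger} have a version with bounded integer values when $d\ge3$?

\item Jaeger's theorem does not require the graph to be cubic. Does Corollary~\ref{dichotomy} remain true for polytopes that are not simple, with the condition $n\ge2j$ alone in (3)?
\end{enumerate}

\end{document}
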